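\documentclass{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\newcommand{\br}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Bulk universality via weighted polynomials]{Bulk universality of $\beta$ ensembles with arbitrary continuous potentials via weighted polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove bulk universality at a fixed energy for $\beta$ ensembles on the line, for every $\beta>0$ and every continuous confining potential. At almost every point where the equilibrium measure has positive density, the rescaled points converge to $\Sine$ and the characteristic polynomial converges to the stochastic zeta function. Nothing is assumed about the equilibrium measure or its support. We prove the same for the ensemble of an arbitrary compactly supported measure, at every point where that measure has a positive finite derivative. The second result was known for $\beta=2$. The first appears to be new even in that case.
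\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns $\beta$ ensembles with irregular weights. Given $\beta>0$ and a positive measure $\lambda$ on $\R$, the ensemble $\beta E(n,\lambda)$ consists of $n$ random points with joint law proportional to
\begin{equation}\label{ensemble}
\prod_{i<j}|x_i-x_j|^\beta\; d\lambda(x_1)\cdots d\lambda(x_n).
\end{equation}
The choices $(2-x)^a(2+x)^b\,dx$ on $[-2,2]$ and $e^{-\beta nx^2/4}dx$ give the Jacobi and Gaussian ensembles. These have matrix models built from independent variables, so their characteristic polynomials can be studied through Pr\"ufer phases, as Ryckman \cite{Ryc} does in the circular and Jacobi cases. No such model is available for general $\lambda$. The bulk universality conjecture asserts that the local behavior is nevertheless the same.

The expected limit is the stationary process $\Sine$, the bulk limit of the Gaussian ensemble \cite{VV} (see also \cite{KS}). We normalize it to have intensity one. Its characteristic polynomial is the stochastic zeta function \cite{VV2},
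$$\zeta_\beta(z)=\lim_{R\to\infty}\prod_{t\in\Sine,\ |t|\le R}\Bigl(1-\frac zt\Bigr).$$
Given a sequence of ensembles, put $t_j=\tau_n(x_j-E)$. We say that \emph{universality holds at $E$ on the scale $\tau_n$} if the following are true as $n\to\infty$.
\begin{enumerate}
\item[(i)] The process $\{t_j\}$ converges in law to $\Sine$. For continuous $\varphi=O(t^{-2})$, the linear statistics $\sum\varphi(t_j)$ converge to those of $\Sine$, in law and with all moments.
\item[(ii)] For some deterministic $b_n\in\R$, the function $e^{-b_nz}\prod(1-z/t_j)$ converges in law to $\zeta_\beta$, locally uniformly on $\C$.
\end{enumerate}
There is no averaging over $E$ in this definition.

For our first result, let $\Sigma\subset\R$ be a closed interval and let $Q:\Sigma\to\R$ be continuous. If $\Sigma$ is unbounded, assume $\liminf_{|x|\to\infty}Q(x)/\log|x|>1$. The equilibrium measure $\mu$ is the probability measure on $\Sigma$ that minimizes
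\begin{equation}\label{energy}
-\iint\log|x-y|\,d\mu(x)\,d\mu(y)+2\int Q\,d\mu .
\end{equation}
We write $\rho$ for the density of its absolutely continuous part. We also allow a fixed weight $w$ that vanishes off $\Sigma$, is positive almost everywhere on $\Sigma$, and satisfies $\int w^p(1+x^2)^{-1}dx<\infty$ for some $p>1$. The main case is $\Sigma=\R$, $w=1$.

\begin{thm}\label{main 1}
Let $\beta>0$ be arbitrary and consider $\beta E(n,e^{-\beta nQ}w\,dx)$. For Lebesgue almost every $E$ with $\rho(E)>0$, universality holds at $E$ on the scale $n\rho(E)$. It holds at every $E$ such that $\mu$ is absolutely continuous near $E$ and $\rho,w$ are continuous and positive at $E$.
\end{thm}

\begin{remark}
Every compactly supported probability measure with continuous logarithmic potential occurs as $\mu$. Thus $\supp\mu$ may be a Cantor set of positive length, $\rho$ may be unbounded on every interval, and $\mu$ may have a singular part with dense support.
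\end{remark}

Our second result concerns a measure that does not vary with $n$. Apart from compact support, its only hypothesis is at the point $E$.

\begin{thm}\label{main 2}
Let $\beta>0$ be arbitrary and let $\lambda$ be a finite measure of compact support. Suppose that the distribution function of $\lambda$ has a positive finite derivative at $E$. Then universality holds for $\beta E(n,\lambda)$ at $E$, on the scale $\tau_n$ determined by
\begin{equation}\label{scale}
\E\sum_{j=1}^n\frac1{1+\tau_n^2(x_j-E)^2}=\pi .
\end{equation}
\end{thm}

Both theorems follow from a criterion whose hypotheses involve no probability. Given $b_n\in\R$, let $\mathcal P_n$ be the space of weighted polynomials $e^{-b_nz}p(z)$ with $\deg p\le n$. Let $\lambda_n$ be measures of infinite support with $\mathcal P_n\subset L^\beta(\lambda_n)$. Put
$$\br t=\sqrt{1+t^2},\qquad \|f\|_n^\beta=\int|f(t)|^\beta\br t^{-2-\beta}\,d\lambda_n(t).$$
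Limits of entire functions are always locally uniform. ``Type'' means exponential type, and ``real'' means real on $\R$.

\begin{thm}\label{criterion}
Assume the following.
\begin{enumerate}
\item[(A)] The measures $\lambda_n$ converge vaguely to Lebesgue measure.
\item[(B)] Every sequence $f_n\in\mathcal P_n$ with $\|f_n\|_n\le1$ is locally bounded, and its limit points have type at most $\pi$.
\item[(C)] For each $\eps>0$ there are $A\geq 0$ and a locally bounded sequence of real $q_n\in\mathcal P_n$, with $\sup_n\int|q_n|^\beta\br t^{-A}d\lambda_n<\infty$, whose limit points have finite type at least $\pi-\eps$.
\end{enumerate}
Then universality holds for $\beta E(n,e^{-\beta b_nt}\lambda_n)$ at $0$ on the scale $1$.
\end{thm}

For $\beta=2$ the ensemble is determinantal, and universality is a question about the Christoffel--Darboux kernel. Smooth potentials were treated in \cite{PS,DKMVZ}. Lubinsky \cite{Lub,Lub2} introduced methods that need very little regularity, and these were developed in \cite{Sim,Tot,ALS}. Eichinger, Luki\'c and Simanek \cite{ELS} then proved sine kernel asymptotics under a condition at a single point; Theorem \ref{main 2} is the analogue of their result for all $\beta$. For varying weights, Levin and Lubinsky \cite{LL} assume that $Q'$ and $\rho$ are continuous near $E$. We know of no earlier result for arbitrary continuous $Q$.

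For general $\beta$, bulk universality was proved by Bourgade, Erd\H{o}s and Yau, first for convex analytic potentials \cite{BEY} and eventually for one-cut regular potentials of class $C^4$ \cite{BEY2}. Shcherbina \cite{Shc} and Bekerman, Figalli and Guionnet \cite{BFG} gave proofs by a change of variables, and \cite{Shc} includes generic analytic potentials with several cuts. All of these use several derivatives of the potential and regular behavior of $\mu$ at its edges. Under weaker hypotheses, \cite{LS,EHL} identify the limit after an average over a macroscopic range of energies. Recently Bourgade and Huang \cite{BH} showed that loop equations can be used to characterize $\Sine$. They verify these equations for $\beta$ ensembles with optimal local laws as input. For related work on the Gibbs equations, see \cite{CL} and its references.

Such local laws are not available in our setting. Their place is taken by Lemma \ref{extremal}, which shows that the random characteristic polynomial grows at least as fast as any deterministic weighted polynomial. Its proof is a localized form of an exchange argument used for planar gases by Ameur and Romero \cite{Ame,AR}. Passing to entire functions of exponential type follows \cite{Lub2}. Once the limit points are under control, we need a uniqueness theorem of the kind in \cite{BH}. We include a proof, since we need it for all $\beta$ and under a weak condition at infinity. It attaches Gamma distributed weights to the points, as suggested by \cite{KN,VV3}, to produce a Pr\"ufer phase without a matrix model.

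Section \ref{background} lists the classical facts we use. Theorem \ref{criterion} is proved in Sections \ref{limits} and \ref{law}, Theorem \ref{main 2} in Section \ref{fixed}, and Theorem \ref{main 1} in Section \ref{varying}.

\section{Function theory background}\label{background}

We begin with entire functions; see \cite[Lectures 16--17]{Lev}. Suppose that $f\not\equiv0$ has finite type $\sigma$ and $\int|f|^\beta\br t^{-A}dt\le1$. Then $f$ is in the Cartwright class, so $\log|f(z)|-\sigma|\im z|$ is at most the Poisson integral of $\log|f|$. Jensen's inequality gives
\begin{equation}\label{PP}
|f(z)|\le|z+i|^{A/\beta}e^{\sigma\im z},\qquad \im z\ge1 .
\end{equation}
Moreover $\sigma=\limsup_{|y|\to\infty}|y|^{-1}\log|f(iy)|$. If $f$ is real and $f(0)\ne0$, then
\begin{equation}\label{product}
f(z)=f(0)\lim_{R\to\infty}\prod_{f(t)=0,\ |t|\le R}(1-z/t).
\end{equation}
If $f$ is real and $\sigma>0$, then $f$ has infinitely many zeros.

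If $H$ is positive and harmonic in the upper half-plane, then $|\nabla H|\le H/\im z$ and $H(iy)/y$ is nonincreasing. A Herglotz function $m$ satisfies
\begin{equation}\label{herglotz}
|m(z)|\le C|m(i)|\frac{1+|z|^2}{\im z},\qquad |m'(z)|\le\frac{|m(z)|}{\im z}.
\end{equation}
If $v\ge0$ on $\R$ and $\mathsf Pv$ denotes its Poisson integral in both half-planes, then
\begin{equation}\label{area}
\frac1{\pi L^2}\int_{|z|\le L}\mathsf Pv\,d^2z\le CL\int\frac{v(t)\,dt}{L^2+t^2}.
\end{equation}

Next we recall some potential theory from \cite[I.1.3, I.4.8, IV.4.5]{ST}. Write $U^\nu(z)=\int\log|z-x|\,d\nu(x)$.

\begin{prop}\label{equilibrium}
The measure $\mu$ has compact support. For a suitable constant $c$, the function $U=U^\mu+c$ is continuous on $\C$, at most $Q$ on $\Sigma$, and equal to $Q$ on $\supp\mu$. If $\Sigma$ is compact, the same holds for the minimizer of \eqref{energy} with any prescribed mass.
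\end{prop}

\begin{prop}[de la Vall\'ee Poussin]\label{dlvp}
Let $\nu_1,\nu_2$ have compact support and continuous potentials. If $h=U^{\nu_1}-U^{\nu_2}-c\ge0$ on $\C$, then $\nu_2\le\nu_1$ on the set $\{h=0\}$.
\end{prop}

Any measure dominated by a measure with continuous potential also has continuous potential. Finally, we need three classical estimates.

\emph{Remez.} If $\deg p\le n$ and $|p|\le1$ on all but a fraction $\delta\le1/2$ of an interval, then $|p|\le e^{Cn\sqrt\delta}$ on that interval.

\emph{Zygmund.} Let $D$ be harmonic in the upper half-plane, with $D(i)=0$, and suppose its conjugate takes values in an interval of length $\pi$. Then, with an absolute constant $C$,
\begin{equation}\label{zygmund}
\int e^{|D(t)|/2}\br t^{-2}dt\le C,\qquad |D(z)|\le C\log(2+|z|)\quad(\im z\ge1).
\end{equation}

\emph{Marcinkiewicz.} If $F\subset\R$ is closed and $a>0$, then for almost every $E\in F$,
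\begin{equation}\label{marc}
\int_{|x-E|\le1}\frac{\dist(x,F)^a}{|x-E|^{1+a}}\,dx<\infty .
\end{equation}

\section{Limits of characteristic polynomials}\label{limits}

In this section and the next we assume (A)--(C). Let $t_1,\dots,t_n$ be a sample from $\beta E(n,e^{-\beta b_nt}\lambda_n)$, and set
$$P_n(z)=c\,e^{-b_nz}\prod_j(z-t_j),\qquad S_n=\sum_j\br{t_j}^{-2}.$$
The random constant $c>0$ is chosen so that $\|P_n\|_n=1$.

\begin{lemma}\label{extremal}
Let $q\in\mathcal P_n$ be deterministic, of degree less than $n$, and such that $\int|q|^\beta\br t^{3\beta}d\lambda_n\le1$. There is a random variable $K\ge0$ with $\E K\le1$ such that
$$|q(z)|\le\frac{K^{1/\beta}(1+S_n)^{1+1/\beta}}{|\im z|}\,|P_n(z)|\qquad\text{for all }z\notin\R .$$
\end{lemma}

\begin{proof}
Put $p_j(t)=P_n(t)/(t-t_j)$ and $S^{(j)}=S_n-\br{t_j}^{-2}$, and define
$$K=\sum_j\frac{|q(t_j)|^\beta\br{t_j}^{3\beta}}{1+S^{(j)}}\int\Bigl|\frac{p_j(t)}{p_j(t_j)}\Bigr|^\beta\br t^{-2}\,d\lambda_n(t).$$
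Up to a constant factor, $p_j$ does not depend on $t_j$. Given the other points, $t_j$ has law proportional to $|p_j|^\beta d\lambda_n$. So the conditional expectation of the $j$th term is at most
$$\frac1{1+S^{(j)}}\cdot\frac{\int|p_j|^\beta\br t^{-2}d\lambda_n}{\int|p_j|^\beta d\lambda_n},$$
which is the conditional expectation of $\br{t_j}^{-2}/(1+S^{(j)})$. Since $1+S^{(j)}\ge S_n$, summing over $j$ gives $\E K\le1$.

From $|t-t_j|\le\br t\br{t_j}$ and $\|P_n\|_n=1$ we get $\int|p_j|^\beta\br t^{-2}d\lambda_n\ge\br{t_j}^{-\beta}$. Therefore
$$\Bigl|\frac{q(t_j)}{P_n'(t_j)}\Bigr|\le\bigl(K(1+S_n)\bigr)^{1/\beta}\br{t_j}^{-2}.$$
Insert this in the Lagrange formula $q(z)/P_n(z)=\sum_jq(t_j)/(P_n'(t_j)(z-t_j))$.
\end{proof}

\begin{prop}\label{tight}
Every subsequence has a further subsequence along which $S_n$ has bounded moments of all orders and $P_n$ converges in law. Almost surely the limit $P$ is real, has only real zeros, has type $\pi$, and satisfies $\int|P|^\beta\br t^{-2-\beta}dt\le1$. The Herglotz function $m=-P'/P$ satisfies
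\begin{equation}\label{infinity}
\lim_{y\to\infty}m(iy)=i\pi\ \text{ a.s.},\qquad Y:=1+\sup_{y\ge1}|m(iy)|\ \text{ has all moments.}
\end{equation}
\end{prop}

\begin{proof}
Take $q_n$ from (C) with $\eps<\pi$, and pass to a subsequence with $q_n\to q$. The function $q$ has infinitely many zeros. Select finitely many of them, at least $3+A/\beta$ in number, including all those located at $i$. By Hurwitz's theorem they are limits of zeros of $q_n$. Divide $q_n$ by the corresponding linear factors and by a large constant. The new $q_n$ satisfy the hypothesis of Lemma \ref{extremal}. Their limit, still called $q$, has the same type as before, and $q(i)\ne0$.

By (B), the $P_n$ lie in a fixed compact set of entire functions. Also
$$|P_n(2i)/P_n(i)|^2=\prod_j\bigl(1+3\br{t_j}^{-2}\bigr)\ge4^{S_n}.$$
With $K_n$ from Lemma \ref{extremal}, it follows that for large $n$
$$cK_n^{-1/\beta}(1+S_n)^{-1-1/\beta}\le|P_n(i)|\le C\,2^{-S_n}.$$
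Hence $S_n$ and $-\log|P_n(i)|$ are both at most $C\log(2+K_n)$, so they have uniformly exponential upper tails.

Pass to a subsequence along which $(P_n,K_n)$ converges in law. The variable $-\log|P(i)|$ has an exponential upper tail, so $P\not\equiv0$ and its zeros are real. By (A) and (B), $P$ satisfies the stated integral bound and has type at most $\pi$. Lemma \ref{extremal} shows that $q/P$ is almost surely bounded on $|\im z|\ge1$, so the type of $P$ is at least $\pi-\eps$. Repeating this for smaller $\eps$ along further subsequences does not change the law of $P$. Thus the type is $\pi$.

Since $|P(x+iy)|$ increases with $y>0$, \eqref{PP} shows that for a deterministic $C$ the harmonic function
$$H(z)=\pi\im z+C\log|z+i|+C-\log|P(z)|$$
is positive in the upper half-plane. For $y\ge1$ we have $|\nabla H(iy)|\le H(iy)/y\le H(i)$. The monotone quantity $H(iy)/y$ tends to $0$ because the type is exactly $\pi$. This proves \eqref{infinity}.
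\end{proof}

Fix such a limit, and now let $t_j$ denote the zeros of $P$. Let $\mathcal M$ be the space of Herglotz functions, including real constants, whose measures on $\R$ are integer-valued. It carries the topology of locally uniform convergence, in which the sets $\{|m(i)|\le C\}$ are compact. Each $m\in\mathcal M$ equals $-f'/f$ for a real entire $f$, and we put
$$V(t,m)=|f(t)/f(i)|^\beta.$$
This is jointly continuous, since $|f(x+iy)|$ increases with $|y|$ and so the functions $f/f(i)$ form a normal family as $m$ ranges over a compact set. Write $m_j(z)=m(z)-(t_j-z)^{-1}$.

\begin{lemma}\label{gibbs}
There is a locally finite measure $\Gamma$ on $\mathcal M$ such that
\begin{equation}\label{campbell}
\E\sum_j\delta_{(t_j,m_j)}=V(t,m)\,dt\,d\Gamma(m).
\end{equation}
In particular the zeros of $P$ are almost surely simple.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the left side, and let $\mathcal C_n$ be the same measure for $P_n$. The conditional law of one point given the others shows that $d\mathcal C_n=V\,d\lambda_n\,d\Gamma_n$ for some measure $\Gamma_n$. For $F\in C_c(\R\times\mathcal M)$, the sum $\sum_jF(t_j,m_j)$ is a bounded continuous function of $m$. Hence $\mathcal C_n\to\mathcal C$ vaguely.

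Fix a nonzero $\varphi\ge0$ in $C_c(\R)$. By (A), $I_n(m)=\int\varphi V(\cdot,m)\,d\lambda_n$ converges locally uniformly to a positive continuous function. So $\int F\,d\Gamma_n=\int\varphi F I_n^{-1}d\mathcal C_n$ converges for every $F\in C_c(\mathcal M)$. Thus $\Gamma_n$ has a vague limit $\Gamma$, and \eqref{campbell} follows. The last claim holds because $V(t,m)=0$ when $t$ is a pole of $m$.
\end{proof}

\section{The limiting law}\label{law}

We now show that \eqref{infinity} and \eqref{campbell} determine the law of $\{t_j\}$. Put $\theta=\beta/2$ and $r_z(t)=1/(t-z)$. Let $\mathcal R$ be the space of rational functions that vanish at infinity and have no real poles. For $a\in\mathcal R$ set
$$a_\infty=\lim_{t\to\infty}ta(t),\qquad [a](s,t)=\frac{a(s)-a(t)}{s-t}\in\mathcal R\otimes\mathcal R .$$
Let $\ell(a)$ be the sum of the residues of $am$ at the poles of $a$, so that $\ell(r_z)=m(z)$. This is a regularized linear statistic. By \eqref{infinity} the Herglotz representation of $m$ has no linear term, so $\ell(a)=\sum a(t_j)$ whenever $a_\infty=0$.

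\begin{lemma}\label{loop}
Let $F$ be a bounded function of $m$ that is continuously differentiable in each $t_j$, with $m_j$ held fixed, and satisfies $|\partial_{t_j}F|\le C\br{t_j}^{-2}$. Then for $a\in\mathcal R$,
$$\E\Bigl[F\Bigl(\theta(\ell\otimes\ell)[a]+(1-\theta)\ell(a')-\theta\pi^2a_\infty\Bigr)+\sum_ja(t_j)\partial_{t_j}F\Bigr]=0 .$$
\end{lemma}

\begin{proof}
Multiplying by a smooth cutoff of $m(i)$ and using \eqref{infinity}, we may assume that $F$ vanishes when $|m(i)|$ is large. For $b\in C_c^\infty(\R)$, integrate the $t$-derivative of
$$b(t)\,F\bigl(m+(t-\cdot)^{-1}\bigr)\,V(t,m)$$
against $dt\,d\Gamma$. Only a compact set of $m$ contributes. On that set $V(\cdot,m)$ has uniformly bounded variation on $\supp b$, since it is log-concave between its zeros. As $\partial_tV=-\beta m(t)V$, Lemma \ref{gibbs} gives
\begin{equation}\label{ibp}
\E\Bigl[F\sum_j\bigl(b'(t_j)-\beta b(t_j)m_j(t_j)\bigr)+\sum_jb(t_j)\partial_{t_j}F\Bigr]=0 .
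\end{equation}

The function $T=\theta m^2+(1-\theta)m'+\theta\pi^2$ has principal part $(z-t_j)^{-2}-\beta m_j(t_j)(z-t_j)^{-1}$ at $t_j$. Choose $\kappa\in C_c^\infty(\C)$ equal to $1$ near $0$, with $\bar\partial\kappa=O(|\im z|^3)$. Put $\kappa_R=\kappa(\cdot/R)$ and $b=a\kappa_R$. For large $R$, the Cauchy--Pompeiu formula shows that the first sum in \eqref{ibp} equals
$$-\sum_{\text{poles of }a}\operatorname{Res}(aT)-\frac1\pi\int aT\,\bar\partial\kappa_R\,d^2z .$$
By \eqref{infinity} and normality, $T(Rz)\to0$ for each nonreal $z$. By \eqref{herglotz}, $|T(Rz)|\le CY^2|\im z|^{-2}$ on $\supp\kappa$. So the integral tends to $0$ in $L^1$ as $R\to\infty$. The remaining term equals $\theta(\ell\otimes\ell)[a]+(1-\theta)\ell(a')-\theta\pi^2a_\infty$. Indeed, both are $-T(z)$ when $a=r_z$, and the general case follows by differentiation in $z$ and linearity. The last sum in \eqref{ibp} converges by domination.
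\end{proof}

Let $\gamma_j$ be independent Gamma variables of shape $\theta$ and scale $1$, independent of $m$. Define
$$W(a)=\theta\ell(a)+\sum_j(\gamma_j-\theta)a(t_j),\qquad G(z)=W(r_z),\qquad B(z)=\frac{G(z)-i\pi\theta}{G(z)+i\pi\theta}.$$
Since $\sum\br{t_j}^{-2}<\infty$, almost surely $G$ is a meromorphic Herglotz function whose poles are the $t_j$. For nonreal $z$, both $G(z)$ and $G'(z)$ are square integrable. The function $B$ is bounded by $1$ in the upper half-plane, and $B(\bar z)=1/\overline{B(z)}$. On $\R$ it is continuous and unimodular, and we write $B=e^{i\psi}$. The $t_j$ are exactly the real solutions of $B=1$.

The next lemma turns the loop equation into a closed system for the phase $\psi$. The computation is similar in spirit to the passage between the BPZ and Knizhnik--Zamolodchikov equations in \cite{RT}.

\begin{lemma}\label{kz}
For finitely many distinct real $x_k$ and integers $e_k$, let $\Pi=\prod_kB(x_k)^{e_k}$. Then $\E\Pi$ is continuously differentiable, and
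\begin{equation}\label{kzeq}
\frac{\partial\,\E\Pi}{\partial x_j}=2\pi ie_j\E\Pi+\frac4\beta\sum_{k\ne j}\frac{e_je_k}{x_j-x_k}\,\E\Bigl[\Pi\bigl(1-\cos(\psi(x_j)-\psi(x_k))\bigr)\Bigr].
\end{equation}
\end{lemma}

\begin{proof}
Take a finite set of nonreal points $z_k$, closed under conjugation, and a combination $\chi=\sum c_kr_{z_k}$ that is purely imaginary on $\R$. Put $g=1/(1-\chi)$. Let $\E_\gamma$ denote the average over the $\gamma_j$ alone, and let $L=\E_\gamma e^{W(\chi)}$. From $\E e^{s\gamma_j}=(1-s)^{-\theta}$ we obtain $\partial_{t_j}L=\theta(\chi'g)(t_j)L$ and, for $f\in\mathcal R$,
\begin{equation}\label{gamma}
\begin{split}
\E_\gamma\bigl[W(f)e^{W(\chi)}\bigr]&=\theta\ell(fg)L,\\
\E_\gamma\bigl[W(f)^2e^{W(\chi)}\bigr]&=\bigl(\theta^2\ell(fg)^2+\theta\ell(f^2g^2)\bigr)L .
\end{split}
\end{equation}
Apply Lemma \ref{loop} with $F=L$ and $a=r_yg$, where $y\notin\R$. Since $a\chi'g-a'=r_y^2g$ and $a_\infty=1$, it reads
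$$\E\Bigl[L\Bigl(\theta(\ell\otimes\ell)[a]+\ell(a')+\theta\ell(r_y^2g)-\theta\pi^2\Bigr)\Bigr]=0 .$$
A direct calculation gives
$$[a]=-(r_yg)\otimes(r_yg)-\sum_kc_k(z_k-y)\,(r_yr_{z_k}g)\otimes(r_yr_{z_k}g),$$
and $a'$ is the restriction of $[a]$ to the diagonal. Multiply the previous equation by $\theta$, and use \eqref{gamma} and $(z-y)r_yr_z=r_z-r_y$. For $\Phi=e^{W(\chi)}$ the result is
\begin{equation}\label{riccati}
\E\bigl[(\theta G'(y)-G(y)^2-\theta^2\pi^2)\Phi\bigr]=\sum_{z_k\ne y}\E\Bigl[\frac{(G(z_k)-G(y))^2}{z_k-y}\,\partial_k\Phi\Bigr].
\end{equation}
Here $\partial_k$ is the Wirtinger derivative in $G(z_k)$. These $\Phi$ are all the characters of the vector $(G(z_k))_{\im z_k>0}$. By approximation, \eqref{riccati} holds for every bounded smooth function of this vector with bounded gradient.

We may assume all $e_k\ne0$. Take $z_k=x_k+i\eps\operatorname{sgn}e_k$, together with their conjugates. Put $B_k=B(z_k)$ and $\Pi_\eps=\prod B_k^{e_k}$. Use \eqref{riccati} with $y=z_j$ and $\Phi=\partial_j\Pi_\eps$. Since
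$$\partial_k\Pi_\eps=\frac{2\pi i\theta e_k\Pi_\eps}{G(z_k)^2+\theta^2\pi^2},$$
we obtain
$$\frac{\partial\,\E\Pi_\eps}{\partial x_j}=2\pi ie_j\E\Pi_\eps+\frac1\theta\sum_{k\ne j}\frac{e_je_k}{z_k-z_j}\,\E\Bigl[\Pi_\eps\Bigl(\frac{B_k}{B_j}+\frac{B_j}{B_k}-2\Bigr)\Bigr].$$
Each monomial in the $B_k$ here has modulus at most $1$. Integrate in $x_j$ and let $\eps\to0$.
\end{proof}

\begin{lemma}\label{unique}
There is at most one law of a continuous unimodular process $B$ on $\R$ that satisfies \eqref{kzeq}.
\end{lemma}

\begin{proof}
It suffices to determine each $\E\Pi$. Let $d=\sum e_k$.

First suppose $d\ne0$. Let $\Pi_r$ be $\Pi$ with all its points shifted by $r$. Summing \eqref{kzeq} over $j$ shows that $X_r=e^{-2\pi idr}\Pi_r$ has constant mean $\E\Pi$. In the same way, $\E X_r\overline{X_s}=\phi(r-s)$ for a continuous function $\phi$. Thus $\phi-|\E\Pi|^2$ is positive definite, and Bochner's theorem gives
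\begin{equation}\label{bochner}
\lim_{R\to\infty}\frac1{\log R}\int_1^R\phi(r)\,\frac{dr}r\ge|\E\Pi|^2 .
\end{equation}
Now apply \eqref{kzeq} to $\Pi_r\overline{\Pi_0}$ and sum over the shifted points. For large $r$,
$$\phi'(r)=-\frac{4d^2}{\beta r}\phi(r)+\frac{e^{2\pi ir}\phi_+(r)+e^{-2\pi ir}\phi_-(r)}r+O(r^{-2}).$$
The functions $\phi_\pm$ come from the cosines. They are finite combinations of terms $e^{-2\pi i(d\pm1)r}\E\Pi'_r\overline{\Pi''_0}$, where $\Pi'$ and $\Pi''$ are monomials of total degree $d\pm1$. By \eqref{kzeq} again, $\phi_\pm'=O(1/r)$. Integration by parts shows that the oscillating term has a bounded primitive. Since $\phi$ is bounded, so is $\int_1^R\phi\,dr/r$. By \eqref{bochner}, $\E\Pi=0$.

Now suppose $d=0$. We may include $x_0=0$ among the points. Then $\Pi=\Phi(\alpha(0))$, where $\Phi$ is a character of a torus and
$$\alpha_k(s)=\psi(e^sx_k)-\psi(0)\pmod{2\pi},\qquad k\ge1.$$
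Evaluate \eqref{kzeq} at the points $e^sx_k$, multiply by $e^sx_j$, and sum over $j$. Using $e_0=-\sum_{k\ge1}e_k$, we find $\frac d{ds}\E\Phi(\alpha(s))=\E\mathcal L_s\Phi(\alpha(s))$, where
$$\mathcal L_s=2\pi e^s\sum_kx_k\partial_k+\frac2\beta\sum_{k,l}\re\bigl[(e^{i\alpha_k}-1)(e^{-i\alpha_l}-1)\bigr]\partial_k\partial_l .$$
This identity extends from characters to all smooth functions on the torus. The operator $\mathcal L_s$ generates the phase diffusion of \cite{KS},
$$dA_k=2\pi x_ke^s\,ds+\frac2{\sqrt\beta}\re\bigl[(e^{iA_k}-1)(dW_1+i\,dW_2)\bigr],$$
where $W_1,W_2$ are independent Brownian motions.

The coefficients are smooth and periodic. So $u(s,\alpha)=\E[\Phi(A(0))\mid A(s)=\alpha]$ is a smooth solution of the backward equation, and $\E\Pi=\E u(s,\alpha(s))$ for all $s<0$. Each $A_k$ solves its own scalar equation, and the difference of two solutions is a martingale that does not change sign. Hence $u(s,\cdot)$ is Lipschitz uniformly in $s$. By continuity of $B$, $\alpha(s)\to0$ as $s\to-\infty$. Therefore $\E\Pi=\lim_{s\to-\infty}u(s,0)$, which depends only on $\beta$, the $x_k$ and the $e_k$.
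\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
By Lemmas \ref{gibbs}, \ref{kz} and \ref{unique}, the zeros of every limit $P$ have the same law, and this law depends only on $\beta$. Section \ref{varying} verifies (A)--(C) for a class of ensembles that includes the Gaussian one, so the law is $\Sine$. In particular $P(0)\ne0$ almost surely, and $P/P(0)=\zeta_\beta$ by \eqref{product}. This proves (ii) and the convergence of the point process.

The total mass $S_n$ of $\sum\br{t_j}^{-2}\delta_{t_j}$ equals $\im(-P_n'/P_n)(i)$. It converges, jointly with the points, to $\im m(i)$, which is the total mass of the limiting measure. So these finite measures converge weakly in law. The moment bounds on $S_n$ give the rest of (i).
\end{proof}

\section{Fixed measures}\label{fixed}

\begin{proof}[Proof of Theorem \ref{main 2}]
Normalize $\lambda$ so that its derivative at $E$ is $1$, and take $b_n=0$. The measures $\lambda^\tau(I)=\tau\lambda(E+I/\tau)$ converge vaguely to Lebesgue measure as $\tau\to\infty$, and $\lambda^\tau([-L,L])\le CL$. Write $\|\cdot\|_\tau$ for the corresponding norm, and put
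$$\Lambda_n(\tau)=\max\{|f(2i)|:\ \deg f\le n,\ \|f\|_\tau\le1\}.$$
This is continuous in $\tau$. For fixed $\tau$ it tends to infinity with $n$, because $\lambda$ has compact support. For fixed $n$, \eqref{PP} with $\sigma=0$ gives $\limsup_{\tau\to\infty}\Lambda_n(\tau)\le C_0:=3^{1+2/\beta}$. So there are $s_n\to\infty$ with $\Lambda_n(s_n)=2C_0$ for large $n$. Let $\mathcal B_n$ be the set of polynomials of degree at most $n$ with $\|f\|_{s_n}\le1$.

To bound $\mathcal B_n$ we use a device from Bernstein's approximation problem \cite[Chapter VI]{Koo}. For $f\in\mathcal B_n$, write $1+|f|^2=|g|^2$ on $\R$, where $\deg g\le n$ and $g$ has no zeros in the closed upper half-plane. Since $\|1\|_{s_n}\le C$, we have $\|g\|_{s_n}\le C$. Therefore
$$\int\frac{\log(1+|f|^2)}{4+t^2}\,dt=\pi\log|g(2i)|\le C .$$
The subharmonic function $\log^+|f|$ is at most its Poisson integral. So \eqref{area} gives $|f(z)|\le e^{C(1+|z|)}$, uniformly in $f$ and $n$.

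Thus every subsequence has a further subsequence along which $\mathcal B_n$ converges, in the Hausdorff sense, to a compact set $\mathcal B$ of entire functions. Let $\pi\sigma<\infty$ be the supremum of their types. Some $f\in\mathcal B$ has $|f(2i)|=2C_0$, so $\sigma>0$ by \eqref{PP}. Each $\mathcal B_n$ is closed under taking real and imaginary parts of the coefficients. Hence types arbitrarily close to $\pi\sigma$ are attained by limits of real elements of $\mathcal B_n$.

Along this subsequence, (A)--(C) therefore hold for $\lambda_n=\lambda^{\sigma s_n}$, and universality holds on the scale $\sigma s_n$. By (i), the left side of \eqref{scale}, with $c\sigma s_n$ in place of $\tau_n$, tends to $\pi/c$ for each $c>0$. It is decreasing in the scale, so $\tau_n/(\sigma s_n)\to1$. Thus every subsequence has a further subsequence along which universality holds on the scale $\tau_n$.
\end{proof}

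\section{Continuous potentials}\label{varying}

In this section we verify (A)--(C) in the setting of Theorem \ref{main 1}. Call $E$ a \emph{continuity point} if it satisfies the hypothesis in the last sentence of that theorem. We first list the properties of $E$ that we use. For an integer $A\ge1$ let $\Omega_A=\supp\mu\cap\{w\ge1/A\}$. Let $F_A$ be the closed set of those $x$ for which
$$|\Omega_A\cap(x-r,x+r)|\ge r,\qquad\mu((x-r,x+r))\le Ar\qquad(0<r\le1/A).$$
We assume:
\begin{enumerate}
\item[(E1)] The distribution function of $\mu$ has derivative $\rho(E)\in(0,\infty)$ at $E$. The point $E$ is a density point of $\supp\mu$ and a Lebesgue point of $w$ and $w^p$, with $w(E)>0$.
\item[(E2)] For some $A$, the point $E$ lies in $F_A$ and \eqref{marc} holds with $F=F_A$ for all $a>0$.
\end{enumerate}
These hold at almost every $E$ with $\rho(E)>0$. They also hold at every continuity point, where $F_A$ contains a neighborhood of $E$ for large $A$.

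Put $\tau_n=n\rho(E)$ and use the variable $t=\tau_n(x-E)$. Let $\mu_n$ be the image of $n\mu$. It converges vaguely to Lebesgue measure, and $\mu_n([-L,L])\le CL$. Define
$$u_n(z)=\pi+\int\Bigl(\log\Bigl|\frac{t-z}{t-i}\Bigr|+\frac{t\re z}{1+t^2}\Bigr)d\mu_n(t),\qquad b_n=-\int\frac{t\,d\mu_n(t)}{1+t^2}.$$
With $U$ as in Proposition \ref{equilibrium}, we have $nU(E+z/\tau_n)=u_n(z)+b_n\re z+\text{const}$. So the rescaled ensemble is $\beta E(n,e^{-\beta b_nt}\lambda_n)$, where
$$d\lambda_n=e^{-\beta u_n(t)}\,e^{-\beta n(Q-U)(x)}\,w_n(t)\,dt,\qquad w_n(t)=w(x)/w(E).$$
The middle factor is at most $1$, and it equals $1$ on $\supp\mu$. By (E1), $w_n\to1$ in $L^1_{loc}$ and $\int w_n^p\br t^{-2}dt\le C$.

\begin{lemma}\label{A}
Condition (A) holds, and $u_n(z)\to\pi|\im z|$ locally uniformly off $\R$.
\end{lemma}

\begin{proof}
The kernel defining $u_n$ is $O(t^{-2})$ at infinity, which gives the second claim. For real $s$ write
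$$\log|t-s|=\log\max(|t-s|,\delta)-\log^+\frac\delta{|t-s|}.$$
If only the first term is kept, $u_n(s)$ converges locally uniformly to a function of size $O(\delta)$. The second term contributes $O(\delta)$ in $L^1_{loc}$. So $u_n\to0$ in $L^1_{loc}(\R)$.

For $s$ in a fixed interval of length $\delta$ and $n$ large, the second term involves a $\mu_n$-mass of at most $4\delta$. By Jensen's inequality, $e^{-ku_n}$ has bounded integral over that interval if $4k\delta<1$. Hence $e^{-u_n}$ is bounded in $L^k_{loc}$ for every $k$. The density of $\lambda_n$ therefore tends to $1$ locally in measure and is locally uniformly integrable.
\end{proof}

The next proof is a Phragm\'en--Lindel\"of argument for a slit domain, in the manner of Benedicks \cite{Ben}.

\begin{lemma}\label{B}
Condition (B) holds.
\end{lemma}

\begin{proof}
Let $f\in\mathcal P_n$ with $\|f\|_n\le1$. All estimates below are uniform in $f$.

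\emph{Step 1: a global bound.} Write $|f|e^{-u_n}=|q|e^{-nU}$, where $q$ is a polynomial of degree at most $n$ in the original variable. Cover $\supp\mu$ by finitely many bounded intervals $I\subset\Sigma$ on which $Q$ oscillates by at most $\eps$. We have $\int_I|q|^\beta e^{-\beta nQ}w\,dx\le Cn^C$, and $w>0$ almost everywhere on $I$. So $|q|\le e^{n(Q+\eps)}$ on $I$ outside a set of measure $o(1)$. By the Remez inequality, $|q|\le e^{n(Q+3\eps)}$ on all of $I$ for large $n$. Since $Q=U$ on $\supp\mu$, the maximum principle off $\supp\mu$ gives
\begin{equation}\label{global}
\log|f|-u_n\le o(n)\qquad\text{uniformly on }\C.
\end{equation}

\emph{Step 2: decay near $F_A$.} Let $\Omega,F$ be the images of $\Omega_A,F_A$ in the variable $t$. Put
$$u_n^*(z)=u_n(z)+\frac{2+\beta}{2\beta}\int_{-1}^1\log|z-s|\,ds+C_1,\qquad v=(\log|f|-u_n^*)^+ .$$
For $C_1$ large, $\int_\Omega|f|^\beta e^{-\beta u_n^*}dt\le1/2$. So $v$ vanishes on $\Omega$ outside a set of measure at most $1/2$. The function $v$ is continuous and subharmonic off $\R$, and $v+u_n^*$ is subharmonic on $\C$.

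Let $x\in F$ and $1\le r\le\tau_n/(2A)$. Then $v$ vanishes on a closed set $Z\subset[x-r,x+r]$ of measure at least $r/2$. The Riesz measure of $u_n^*$ gives mass at most $Cr$ to the disk $|z-x|<2r$. In this disk, let $J$ be the Green potential of that measure, and let $H$ be the harmonic function with boundary values $v$. Then $v-J$ is subharmonic, at most $H$, and at most $0$ on $Z$.

The capacity of $Z$ is at least $r/8$, so its harmonic measure is bounded below on $|z-x|\le r$. By Harnack's inequality, $v\le(1-c)H+J$ there, with an absolute $c>0$. Writing $M(x,r)$ for the mean of $v$ on the circle $|z-x|=r$, we obtain
\begin{equation}\label{decay}
M(x,r)\le(1-c)M(x,2r)+Cr,\qquad\frac1r\int_{x-r}^{x+r}v\,dt\le CM(x,2r)+Cr .
\end{equation}

Let $\mathcal A(L)$ be the average of $v$ over $|z|\le L$, and suppose $1\le L\le\tau_n/(40A)$. For $|t|\le L$ put $r=r(t)=1+\dist(t,F)\le2L$, and let $x\in F$ be nearest to $t$. The interval $I_t=(t-r/2,t+r/2)$ lies in $[x-2r,x+2r]$. Iterate \eqref{decay} up to a radius $R\in[8L,16L)$. For $R'\in[R,2R]$ we have $M(x,R)\le M(x,R')+CL$, and so $M(x,R)\le C\mathcal A(40L)+CL$. Hence, for some absolute $a\in(0,1)$,
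$$\frac1{|I_t|}\int_{I_t}v\le C\Bigl(\frac{r(t)}L\Bigr)^a\bigl(\mathcal A(40L)+L\bigr).$$
The function $r$ is comparable to $r(t)$ on $I_t$. Covering $[-L,L]$ by such intervals with overlap at most two gives
\begin{equation}\label{line}
\frac1{L^2}\int_{-L}^Lv\,dt\le C\eps_L\Bigl(\frac{\mathcal A(40L)}L+1\Bigr),\qquad\eps_L=L^{-1-a}\int_{-2L}^{2L}r(t)^a\,dt .
\end{equation}

\emph{Step 3: summing over scales.} Fix $L_0$ large and $\delta$ small. Put $R=\delta\tau_n$ and $\Lambda=\sup_{L\ge L_0}\mathcal A(L)/L$, which is finite by \eqref{global}. The maximum principle in the two half-disks of radius $R$ gives
$$v\le\mathsf P(v1_{[-R,R]})+C\frac{|\im z|}R\sup v\qquad(|z|\le R/2).$$
By \eqref{area}, \eqref{global} and \eqref{line}, for $L_0\le L\le R/2$,
$$\frac{\mathcal A(L)}L\le C\int_{-R}^R\frac{v\,dt}{L^2+t^2}+o(1)\le C(\Lambda+1)\sum_{k\ge0,\ 2^kL\le2R}\eps_{2^kL}+o(1).$$
For $L>R/2$ the left side is $o(1)$ by \eqref{global}. The last sum is at most
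$$CL_0^{-a}+C\int_{|x-E|\le4\delta}\frac{\dist(x,F_A)^a}{|x-E|^{1+a}}\,dx ,$$
with $C$ independent of $L_0$ and $\delta$. Given $\eta\in(0,1/2)$, by (E2) we can choose $L_0$ and $\delta$ so that $\Lambda\le\eta(\Lambda+1)+o(1)$. Thus $\Lambda\le2\eta+o(1)$.

We have $\log|f|\le u_n^*+v$. The functions $u_n^*$ increase with $|\im z|$, so they are locally bounded above by Lemma \ref{A}. The sub-mean inequality now shows that $f$ is locally bounded. If $f_\infty$ is a limit point, Fatou's lemma shows that the average of $(\log|f_\infty|-\pi|\im z|)^+$ over $|z|\le L$ is $o(L)$. The sub-mean inequality on disks of radius $\eps|z|$ then gives $\log|f_\infty(z)|\le\pi|\im z|+o(|z|)$.
\end{proof}

For (C) we must approximate $nU$ from below by the logarithm of a polynomial. The usual discretization of $\mu$ (see \cite[Chapter VI]{ST}) fails where $\mu$ is very concentrated, so we first place extra mass there. Fix $N=1+2\beta p/(p-1)$.

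Let $\nu$ be a compactly supported measure on $\R$, of mass at most $1$, with continuous potential. Call $\nu$ a \emph{barrier at $E$} if, for a suitable constant, $h=U-U^\nu-\text{const}$ is nonnegative on $\C$ and vanishes at $E$, and if there is a set $O\subset\R$ such that for all small $\eta>0$
\begin{align}
U(x+i\eta)-U(x)&\le\tfrac1N\bigl(U^\nu(x+i\eta)-U^\nu(x)\bigr)+C\eta&&(x\in O),\label{bar1}\\
h(x+i\eta)&\ge c>0&&(x\in\R\setminus O).\label{bar2}
\end{align}

\begin{lemma}\label{barrier}
The following holds at almost every $E$ with $\rho(E)>0$ and at every continuity point.
\begin{enumerate}
\item[(E3)] For each $\eps>0$ there is a barrier $\nu$ at $E$ whose distribution function has a finite derivative $\nu'(E)\ge(1-\eps)\rho(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a continuity point, let $\omega$ be the average over $r\in[\delta,2\delta]$ of the arcsine law on $[E-r,E+r]$. It has bounded density, so $\nu=\mu-s\omega$ is positive if $\delta$ and then $s>0$ are small. The function $h$ is $s$ times the average of the corresponding Green functions. We may take $O=(E-2\delta,E+2\delta)$, since $\mu$ has bounded density on a neighborhood of its closure. Finally $\nu'(E)\to\rho(E)$ as $s\to0$.

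For the other claim we may assume $\int\rho>0$. Let $s>0$ be small. Choose a compact Lebesgue null set $Z$ and a number $A'$ so that
$$\mu_b=\mu|_{\R\setminus Z}-\min(\rho,A')\,dx$$
has mass at most $s$. Choose a compact $X\subset\R\setminus Z$ so that $\mu_g=\min(\rho,A')1_X\,dx$ has mass at least $\int\rho-2s$. Let $\omega$ be $N\mu_b$ plus $s$ times Lebesgue measure on a unit interval disjoint from $X$.

The function $U^{\mu_g}-U^\omega$ is continuous. Let $\nu_0$ be the equilibrium measure of mass $\mu_g(\R)-\omega(\R)>0$ for this potential, on a compact interval $I$ containing all the supports. By Proposition \ref{equilibrium},
$$h=U^{\mu_g}-U^\omega-U^{\nu_0}-\text{const}$$
is nonnegative on $I$ and vanishes on $\supp\nu_0$. It is continuous on the Riemann sphere and harmonic off $I$, so it is nonnegative everywhere. Proposition \ref{dlvp} gives $\nu_0\le\mu_g$.

Off $X$, the function $h$ is superharmonic and not harmonic. Hence it is strictly positive there, including at infinity. Put $\nu=\nu_0+\omega+\mu-\mu_g$, and let $O$ be a neighborhood of $X$ at positive distance from $Z$. Then \eqref{bar2} holds. So does \eqref{bar1}, because $\nu\ge N\mu_b$, while $\mu-\mu_b$ has bounded density off $Z$.

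The density $\rho_s$ of $\nu_0$ satisfies $\rho_s\le\rho$ and $\int(\rho-\rho_s)\le(N+3)s$. So $\rho_s\to\rho$ almost everywhere along $s=2^{-k}$. Almost every $E$ with $\rho_s(E)>0$ lies in $\supp\nu_0$, so that $h(E)=0$, and has $\rho_s(E)\le\nu'(E)<\infty$.
\end{proof}

\begin{lemma}\label{C}
If (E1) and (E3) hold, then so does (C).
\end{lemma}

\begin{proof}
Take $\nu$ from (E3). Let $\nu_n$ be the image of $n\nu$ in the variable $t$, and put $h_n(z)=nh(E+z/\tau_n)$. Let $p_n$ be the monic polynomial with a zero at each jump of $t\mapsto\lfloor\nu_n((-\infty,t])\rfloor$. Its degree is at most $n$. Put $D=\log|p_n|-U^{\nu_n}-\text{const}$, with $D(i)=0$. Up to a sign and a constant, the boundary values of the conjugate of $D$ are $\pi$ times the fractional part of $\nu_n((-\infty,t])$. So \eqref{zygmund} applies.

Let $q_n$ be the positive multiple of $e^{-b_nz}p_n$ for which
$$\log|q_n|=u_n-h_n+D .$$
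Since $h_n\ge0$ and $|q_n(x+iy)|$ increases with $|y|$, the sequence $q_n$ is locally bounded and its limit points have type at most $\pi$. Since $h(E)=0$, for $y>0$ we have
$$h_n(iy)=\frac12\int\log\Bigl(1+\frac{y^2}{t^2}\Bigr)d(\mu_n-\nu_n)(t)\longrightarrow\pi y\Bigl(1-\frac{\nu'(E)}{\rho(E)}\Bigr)\le\pi\eps y .$$
So the limit points have type at least $(1-\eps)\pi$.

It remains to bound $q_n$ on $\R$. Put $d_1=u_n(t+i)-u_n(t)$ and $d_2=U^{\nu_n}(t+i)-U^{\nu_n}(t)$. The inequality $|q_n(t)|\le|q_n(t+i)|$ and the definition of $q_n$ give, respectively,
\begin{align*}
\log|q_n(t)|-u_n(t)&\le d_1-h_n(t+i)+D(t+i),\\
\log|q_n(t)|-u_n(t)&=d_1-d_2-h_n(t+i)+D(t).
\end{align*}
If $x=E+t/\tau_n\notin O$, use the first line. Here $d_1=o(n)$ by uniform continuity of $U$, while $h_n(t+i)\ge cn$ by \eqref{bar2}. If $x\in O$, average the two lines with weights $1-1/N$ and $1/N$. Here $d_1-d_2/N\le C$ by \eqref{bar1}. In both cases, for large $n$,
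$$\log|q_n(t)|-u_n(t)\le C\log(2+|t|)+|D(t)|/N .$$
For a sufficiently large exponent $A$ it follows that
$$\int|q_n|^\beta\br t^{-A}d\lambda_n\le C\int e^{\beta|D|/N}w_n\br t^{-2}dt .$$
This is bounded, by H\"older's inequality, \eqref{zygmund} and the choice of $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main 1}]
Properties (E1)--(E3) hold at almost every $E$ with $\rho(E)>0$ and at every continuity point. At such a point, Lemmas \ref{A}, \ref{B} and \ref{C} verify the hypotheses of Theorem \ref{criterion}.
\end{proof}

\end{document}
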